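# Three-manifolds with complete metrics of positive scalar curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** An orientable 3-manifold admits a complete metric of positive scalar curvature if and only if it is a possibly infinite connected sum of spherical space forms, copies of $S^2\times S^1$ and copies of $S^1\times\mathbb R^2$. No curvature bound, decay rate or topological finiteness is assumed. We also settle the non-orientable case, and the orientable case with mean convex, possibly noncompact, boundary.

## 1. Introduction

Which 3-manifolds carry a complete metric with scalar curvature $R>0$? This is Problem 27 in Yau's list [Y]. Its version with mean convex boundary is the existence question behind the deformation theorems of Cruz and Silva Santos [CS]. The best previous results are as follows.

* The closed case is due to Perelman [P], and the compact case with mean convex boundary to Carlotto and Li [CaL].
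* If $R\ge1$, an orientable manifold is a possibly infinite connected sum of spherical space forms and copies of $S^2\times S^1$. This is due to Bessières–Besson–Maillot [BBM] for bounded geometry, and to Gromov [G] and J. Wang [W2] in general. Balacheff–Gil Moreno de Mora Sardà–Sabourau [BGS] and S. Chen [C] extended it to quadratic decay with a large enough constant.
* Without a quantitative lower bound on $R$, classifications were known for special topological types. After work of J. Wang [W1], Chodosh–Lai–Xu [CLX] and Yan–Zhu [YaZ], You and Zhang [YoZ] proved that a contractible manifold must be $\mathbb R^3$ and that an open handlebody must have genus at most one.

We solve the general problem. A *sphere system* is a locally finite family of disjoint embedded 2-spheres. Its *pieces* are the connected manifolds obtained by cutting along the spheres and capping each new boundary sphere with a ball.

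**Theorem A.** *A connected orientable 3-manifold without boundary admits a complete metric with $R>0$ if and only if it has a sphere system each of whose pieces is a spherical space form or $S^1\times\mathbb R^2$.*

The spheres need not separate, so $S^2\times S^1$ summands are included. The manifold $\mathbb R^3$ is an infinite sum of copies of $S^3$. A piece $S^1\times\mathbb R^2$ may contain infinitely many caps.

**Corollary.** *Let $M$ be a connected orientable 3-manifold without boundary that has a complete non-flat metric with $R\ge0$.*

1. *$\pi_1(M)$ is a free product of a free group and at most countably many finite groups.*
2. *If $M$ is open and irreducible, it is diffeomorphic to $\mathbb R^3$ or $S^1\times\mathbb R^2$.*
3. *If $H^1(M;\mathbb Z)=0$, then $M$ has a complete metric with $R\ge1$.*

**Theorem B.** *A connected orientable 3-manifold with boundary admits a complete metric with $R>0$ and boundary mean curvature $H\ge0$ if and only if some locally finite family of disjoint spheres and properly embedded discs splits it, after the new spheres are capped, into spherical space forms and copies of*
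$$S^1\times\mathbb R^2,\qquad B^3,\qquad \mathbb R^2\times[0,1],\qquad S^1\times\mathbb R\times[0,\infty).$$

By [CS, Theorem 1.1], weakening $R>0$ to $R\ge0$ here adds only flat manifolds.

**Theorem C.** *A non-orientable 3-manifold without boundary admits a complete metric with $R>0$ if and only if its orientation cover does.*

**Method.** An open 3-manifold need not have any prime decomposition [Sco, Ma]. We show that one exists as soon as $R>0$ outside a compact set (Theorem 4.3). The main new ingredient is a Borsuk–Ulam argument: up to bounded codimension, second homology is spanned by spheres avoiding a given compact set (§3).

We then exhaust each open piece by balls or solid tori (§5). Looking for low-genus exhaustions is the strategy of [CLX, YaZ, YoZ]. We use a different equation, which combines Stern's level set method [St], the gradient term of [HKK] and the shielding idea of [LUY].

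Finally, stable discs, used as in [W1], show that the solid tori eventually wrap once around each other. The results of §§3–4, applied to a branched cover, show that they are eventually unknotted (§6).

## 2. Preliminaries

Manifolds are smooth and, except in §7.2, oriented. Homology has real coefficients unless indicated. A *domain* is a compact 3-dimensional submanifold, and $|\Sigma|$ denotes area. To *cut* along a surface is to delete an open product neighbourhood of it.

We use standard 3-manifold topology and geometrization [P] freely. In particular, a connected orientable 3-manifold is irreducible if and only if $\pi_2=0$, and a compact one has a finite sphere system with irreducible pieces (Kneser).

For $Y\subset X$ with $X$ connected, let $\langle Y\rangle\subset\pi_2(X)$ be the $\pi_1(X)$-submodule generated by all maps $S^2\to Y$.

**(T1)** If $Y^-$ is obtained from a 3-manifold $Y\subset X$ by cutting along finitely many disjoint spheres and discs, then $\langle Y^-\rangle=\langle Y\rangle$. A finite sphere system with irreducible pieces generates $\pi_2$ as a module. Both statements follow from the Mayer–Vietoris sequence in the universal cover.

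**(T2)** Let $P^\circ\subset X$ be a connected 3-dimensional submanifold, closed as a subset and bounded by spheres. Let $P$ be $P^\circ$ with these spheres capped. The inclusion $P^\circ\to P$ is an isomorphism on $\pi_1$ and is onto on $\pi_2$ and $H_2$. It extends to a *collapse map* $X\to P$ that is null-homotopic on $X\setminus P^\circ$. To define it, map an outer collar of each sphere first onto the cap and then along a path to a base point. Send everything else to the base point.

**Proof of sufficiency in Theorem A.** Give the spherical pieces round metrics, and give $S^1\times\mathbb R^2$ the product metric of a circle and a paraboloid. In each piece choose small disjoint balls with summable radii around the centres of the caps. The Gromov–Lawson construction [GL] changes the metric in each punctured ball so that it ends in a thin round cylinder, keeping $R>0$. Join corresponding cylinders by necks of length at least one and slowly varying radius.

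A path of finite length crosses only finitely many necks. It therefore eventually stays in one piece and its adjacent necks. Since the radii are summable, it stays in a compact set, so the metric is complete. $\square$

If all pieces are spherical, this construction can keep $R\ge1$. It is carried out in normal coordinates, so it can also be made equivariant under an isometric involution.

## 3. Spheres that avoid a compact set

Call $(X,K)$ *admissible* if $(X,g)$ is a complete connected 3-manifold without boundary, $K$ is a possibly empty domain, and $R>0$ on $X\setminus\operatorname{int}K$. Let $A(X,K)\subset H_2(X)$ be the span of the classes of maps $S^2\to X\setminus K$.

**Lemma 3.1.** *Let $(X,K)$ be admissible and let $U$ be a neighbourhood of $K$. There is $\delta>0$ such that every closed embedded oriented surface $Z$ with $[Z]\notin A(X,K)$ is homologous to a closed immersed surface $\Sigma$ with*
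$$|\Sigma|\le|Z|,\qquad |\Sigma\cap U|\ge\delta .$$
*In particular, if $R>0$ everywhere, then $H_2(X)$ is spanned by spheres.*

*Proof.* Cut $X$ along $Z$ and glue $\mathbb Z$ copies of the result in a row. In this cover, one lift $Z_0$ of $Z$ bounds an open set $E_0$. Discard the components that miss $Z_0$. Smoothing the signed distance to $Z_0$ gives a smooth proper function $\rho$ with $|\nabla\rho|\le1$ that is negative exactly on $E_0$.

Choose a nonzero even bump function $0\le\psi\le1$, so small that $R>2\psi(\rho)$ at all points not lying over $K$. The solution of
$$y'=\tfrac12y^2+\psi,\qquad y(0)=0$$
is odd and blows up at finite times $\pm L$. After scaling $\rho$ down slightly, $\pm L$ are regular values. Put $h=-y(\rho)$. By the existence theorem for Gromov's $\mu$-bubbles ([Z, Proposition 2.1], [CL]), the functional
$$|\partial E|-\int(\chi_E-\chi_{E_0})h=|\partial E|+\int_{E\triangle E_0}|h|$$
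has a smooth minimizer among sets with $E\triangle E_0\Subset\{|\rho|<L\}$. Let $\Sigma$ be its boundary, immersed in $X$ by the covering map. It is homologous to $Z$, has mean curvature $h$, and satisfies $|\Sigma|\le|Z|$.

Stability with a constant test function, the Gauss equation and Gauss–Bonnet give, for each component $\Sigma_0$,
$$4\pi\chi(\Sigma_0)\ge\int_{\Sigma_0}\big(R+\tfrac32h^2-2|\nabla h|\big)\ge\int_{\Sigma_0}\big(R+\tfrac12h^2-2\psi(\rho)\big).$$
So a non-spherical component contains a point over $K$ where $\frac12h^2\le2+\max_K|R|$. Since $|\nabla h|\le\frac12h^2+1$, the mean curvature is bounded on a ball around that point, with bound and radius independent of $Z$. The monotonicity formula then gives $|\Sigma\cap U|\ge\delta$.

Now suppose that all components are spheres and $|\Sigma\cap U|<\delta$. Let $K_s\subset U$, $0<s\le1$, be the enlargements of $K$ through a fixed collar. By the coarea formula, some $\partial K_s$ meets $\Sigma$ transversally in curves of total length at most $C\delta$. For small $\delta$, these bound singular discs in $\partial K_s$ of total area at most $C\delta$. Cutting and capping writes $\Sigma$ as a sum of singular spheres missing $K$ and an integral cycle in $K_1$ of area at most $C\delta$.

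Fix closed 2-forms on $K_1$ with integral periods whose classes span $H^2(K_1)$. For small $\delta$, they all integrate to zero over this cycle. Hence $[Z]\in A(X,K)$, a contradiction.

For the last assertion take $K=U=\emptyset$. $\square$

**Proposition 3.2.** *Let $(X,K)$ be admissible. There is a constant $c$ such that for every connected $d$-sheeted cover $X'\to X$, with $K'$ the preimage of $K$,*
$$\dim H_2(X')/A(X',K')\le cd.$$

*Proof.* We may assume $K\neq\emptyset$.

*Step 1: three linear conditions force a minimizer to vanish locally.* Let $B$ be a coordinate ball about a point $p$, with an orthonormal frame $e_1,e_2,e_3$. We claim that a smaller concentric ball $B'$ has the following property.

> If $u\in BV(B)$ has least gradient, $0\le\zeta\in C_c(B')$, and $\int\zeta\langle Du,e_i\rangle=0$ for $i=1,2,3$, then $\int\zeta\,|Du|=0$.

The sets $\{u>t\}$ are nested and minimize perimeter [BDG], so their boundaries are smooth. If $B'$ is small enough, independently of $u$, then the inner unit normals at any two points of these boundaries in $B'$ differ by less than $1/2$ in the frame. Otherwise, compactness and regularity for perimeter minimizers would give two nested smooth sets whose boundaries pass through $p$ with different inner normals, which is impossible. The coarea formula now gives a constant combination $e$ of the $e_i$ with $\langle Du,e\rangle\ge\frac12|Du|$ on $B'$. This proves the claim.

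Choose $m$ such pairs $B_a'\subset B_a$ and functions $0\le\zeta_a\in C_c^\infty(B_a')$ such that $\zeta=\sum\zeta_a$ is positive on $K$. We prove the proposition with $c=3m$. The pairs lift to $md$ such pairs in $X'$, so it suffices to treat $d=1$.

Suppose the bound fails. Then there is a subspace $V\subset H_2(X)$ of dimension $3m+1$, spanned by integral classes, with $V\cap A(X,K)=0$.

*Step 2: Borsuk–Ulam.* Identify $H_2(X)$ with $H^1_c(X)$, and define the seminorm $\|\alpha\|_g=\inf\int|\omega|$, taken over compactly supported closed 1-forms in the class $\alpha$. Thom forms show that $\|[\Sigma]\|_g\le|\Sigma|$ for closed immersed surfaces. A form in an integral class is the differential of a map to $\mathbb R/\mathbb Z$ that vanishes outside a compact set. By the coarea formula, the seminorm of an integral class is therefore the infimum of the areas of its embedded representatives.

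Let $S\cong S^{3m}$ be a Euclidean unit sphere in $V$. For each $n$ there is a continuous odd map $\alpha\mapsto\omega_n(\alpha)$, from $S$ to a finite-dimensional space of forms, with
$$[\omega_n(\alpha)]=\alpha,\qquad\int|\omega_n(\alpha)|<\|\alpha\|_g+1/n .$$
Indeed, fix a linear choice $s$ of representatives on $V$. Near $\alpha_0$ use $\omega_0+s(\alpha-\alpha_0)$, where $\omega_0$ nearly minimizes in $\alpha_0$. Patch with a partition of unity and take the odd part. Both operations preserve the inequality, by convexity.

The Borsuk–Ulam theorem gives $\alpha_n\in S$ such that $\omega_n=\omega_n(\alpha_n)$ satisfies the $3m$ equations
$$\int\zeta_a\,\omega_n(e_i)=0. \tag{3.1}$$
Pass to a subsequence with $\alpha_n\to\alpha\in S$.

On $B_a$ write $\omega_n=du_n$, with $u_n$ of mean zero. Along a subsequence, $u_n\to u$ in $L^1$, with $u\in BV$, and the traces converge in $L^1(\partial D)$ for almost every concentric ball $D\Subset B_a$. Let $w\in BV$ equal $u$ outside a compact subset of $D$. Replacing $u_n$ by $w$ in $D$ and smoothing does not change the class of $\omega_n$. Hence
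$$\int_D|du_n|\le|Dw|(D)+\int_{\partial D}|u_n-u|+\frac1n .$$
By lower semicontinuity, $u$ has least gradient. Taking $w=u$ shows also that $|du_n|\to|Du|$ weakly as measures. The equations (3.1) pass to the limit, so Step 1 gives
$$\int\zeta\,|\omega_n|\to0. \tag{3.2}$$

*Step 3: an integral class.* Put $g'=(1+\tau\zeta)g$, with $\tau>0$ so small that $(X,K)$ is admissible for $g'$. Both the area element and the density $|\omega|\,dv$ are multiplied by $1+\tau\zeta$. So (3.2) gives $\|\alpha\|_{g'}=\|\alpha\|_g$.

By Dirichlet's approximation theorem, there are integers $q\to\infty$ and integral classes $\beta_q\in V$ with $\beta_q-q\alpha\to0$. Thus for each $\varepsilon>0$ there is a nonzero integral class $\beta\in V$ with an embedded representative $Z$ such that $|Z|_{g'}<\|\beta\|_g+\varepsilon$.

Apply Lemma 3.1 to $g'$ and $U=\{\zeta>\frac12\min_K\zeta\}$. The resulting surface satisfies
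$$\tau\int_\Sigma\zeta\,dA_g=|\Sigma|_{g'}-|\Sigma|_g\le|Z|_{g'}-\|\beta\|_g<\varepsilon .$$
For small $\varepsilon$ this contradicts $|\Sigma\cap U|_{g'}\ge\delta$. $\square$

## 4. Prime decomposition

Let $N$ be a connected 3-manifold without boundary. Let $W\subset N$ be the complement of the interiors of a locally finite family of disjoint balls. Suppose $W$ is injectively immersed in $X$, not necessarily properly. A finite cover $X'\to X$ induces a cover $W'\to W$, which extends to a cover $N'\to N$.

**Lemma 4.1.** *Suppose that $(X,K)$ is admissible and that*

$(*)$ *for every finite cover, each class in $H_2(W')$ whose image lies in $A(X',K')$ vanishes in $H_2(N')$.*

*If $N=P_0\#\cdots\#P_n$ with no $P_i$ diffeomorphic to $S^3$, then $n\le2c+1$.*

*Proof.* Place the $n$ summing spheres in $W$. If $P_i$ is closed, then $\pi_1(P_i)$ is nontrivial and residually finite by geometrization (see [AFW]). So it has a nontrivial finite quotient. The part of $W$ belonging to $P_i$ is a domain in $X$ bounded by spheres, so by (T2) this quotient map extends to $\pi_1(X)$. Let $X'$ be the cover defined by the intersection of the kernels, and let $d$ be its degree.

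The summing spheres have $nd$ lifts to $N'$. Each compact complementary region covers its image at least twice, so there are at most $(n+1)d/2$ such regions. Their boundaries span all linear relations among the lifts in $H_2(N')$. Hence the lifts span a subspace of dimension at least $(n-1)d/2$. By $(*)$ and Proposition 3.2, this is at most $cd$. $\square$

**Proposition 4.2.** *If $(X,K)$ is admissible, there is a compact set $K^+$ with $\pi_2(X)=\langle K^+\rangle+\langle X\setminus K\rangle$.*

*Proof.* We may assume that $X$ is noncompact. After enlarging $K$, we may assume it is nonempty, connected, and has no spherical boundary component. We use a variant of the end reductions of Brin and Thickstun [BT].

Put $W_0=N_0=K$. Given a connected domain $W_i$, choose a domain $\Omega_{i+1}$ containing it in its interior, in such a way that the $\Omega_i$ exhaust $X$. Modify $\Omega_{i+1}$ in two stages.

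1. Compress its boundary in $X\setminus W_i$ as long as possible. Each compression adds a 2-handle or cuts along a disc. We obtain a domain $\Omega^*$ whose non-spherical boundary components are incompressible in $X\setminus W_i$.
2. Cut along a finite sphere system in $\Omega^*\setminus\operatorname{int}W_i$ with irreducible pieces. Include an outer collar of each spherical component of $\partial W_i$ among the deleted neighbourhoods.

Let $W_{i+1}$ be the component of the result that contains $W_i$. Let $N_{i+1}$ be $W_{i+1}$ with its boundary spheres capped.

Then $N_i\subset\operatorname{int}N_{i+1}$. So $N=\bigcup N_i$ and $W=\bigcup W_i$ are as described before Lemma 4.1. The layers $N_{i+1}\setminus\operatorname{int}N_i$ are irreducible. For $i\ge1$, the surface $\partial N_i$ is incompressible in both adjacent layers, because it is incompressible in $X\setminus W_{i-1}$. Hence every component of $N_i\setminus K$ is irreducible.

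By (T1), the modifications do not decrease $\langle\Omega_{i+1}\rangle$, and the discarded components miss $K$. Therefore
$$\pi_2(X)=\langle W\rangle+\langle X\setminus K\rangle. \tag{4.1}$$

We check $(*)$. Let $z$ be a cycle in $W'$ that is homologous in $X'$ to a combination of spheres missing $K'$. For large $i$, the cycle lies over $W_i$ and the homology lies over $\Omega_{i+1}$. We follow this relation through the lifted modifications.

Adding a 2-handle preserves the relation. Before cutting along a disc or sphere, apply (T1) in the complement of $K'$ to replace the spheres in the relation by spheres that also miss the cut. For a disc, the uncut manifold is homotopy equivalent to the cut manifold with an arc attached. For a sphere, the uncut manifold with a 3-cell attached along that sphere is homotopy equivalent to the cut and capped manifold with an arc attached. Arcs do not affect $H_2$, so the relation survives in both cases.

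At the end, project to the components of $N'_{i+1}$. There $z$ is homologous to a combination of spheres in $N'_{i+1}\setminus K'$, and these are null-homotopic. This proves $(*)$.

By Lemma 4.1, $N$ is a finite connected sum of prime manifolds. So it has a finite sphere system with irreducible pieces, which we place in $W$. Let $K^+$ be the union of these spheres. Together with the components of $\partial W$, which miss $K$, they generate $\pi_2(W)$. Now apply (4.1). $\square$

**Theorem 4.3.** *Let $M$ be a complete connected orientable 3-manifold without boundary, with $R>0$ outside a compact set. Then $M$ has a sphere system with irreducible pieces.*

*Proof.* Let $C\subset\operatorname{int}C'$ be domains and put $E=M\setminus\operatorname{int}C$. The double of each of the finitely many components of $E$ has a complete metric with $R>0$ outside a compact set. Apply Proposition 4.2 to these doubles, with $K$ containing both copies of the part in $C'$, and fold back onto $E$. This gives a domain $C''$ with
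$$\langle E\rangle\subset\langle C''\cap E\rangle+\langle M\setminus C'\rangle. \tag{4.2}$$

We construct an exhaustion by domains $\emptyset=C_0\subset C_1\subset\cdots$, each in the interior of the next. Write $E_i=M\setminus\operatorname{int}C_i$ and $B_i=C_{i+2}\cap E_i$. Given $C_0,\dots,C_{i+1}$, choose $C_{i+2}$ so large that
$$\langle E_i\rangle\subset\langle B_i\rangle+\langle E_{i+1}\rangle,\qquad\langle C_{i+1}\rangle\subset\sum_{j\le i}\langle B_j\rangle .$$
The first inclusion is possible by (4.2). The second is possible because $\langle C_{i+1}\rangle$ is finitely generated and, by the earlier steps, $\pi_2(M)=\sum_{j<i}\langle B_j\rangle+\langle E_i\rangle$.

The domains $U_k=B_{2k}\cup B_{2k+1}$ form a locally finite family. They satisfy $\pi_2(M)=\sum\langle U_k\rangle$, and $U_k\cap U_l=\emptyset$ for $|k-l|\ge2$. In each $U_k$ choose a finite sphere system generating $\langle U_k\rangle$. The spheres with $k$ even form a sphere system, as do those with $k$ odd. Make the two systems transverse.

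Remove their intersections by surgering the odd spheres along innermost discs of the even spheres. Each surgery replaces a sphere by two spheres that generate it. The surgeries take place in disjoint thin neighbourhoods of the even spheres, finitely many in each. We obtain a sphere system that generates $\pi_2(M)$.

For each piece $P$, the collapse map is onto on $\pi_2$ and kills all these generators. Hence $\pi_2(P)=0$. $\square$

## 5. Exhausting a piece

In §§5–6, $M$ is complete, connected and without boundary, with $R>0$. We fix an irreducible piece $P$ of a sphere system. For $Y\subset P$, write $Y^\circ$ for $Y$ minus the open caps.

**Lemma 5.1.** *Every connected cover $P'$ of $P$ has $H_2(P')=0$. If $P$ is closed, it is spherical. If $P$ is open, then every closed connected orientable surface in $P$ bounds a domain, and every torus in $P$ is compressible.*

*Proof.* Pull the cover back by the collapse map to a cover $M'$ of $M$. By Lemma 3.1, $H_2(M')$ is spanned by spheres. It surjects onto $H_2(P')$, and $\pi_2(P')=0$. So $H_2(P')=0$.

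A closed irreducible 3-manifold with infinite fundamental group has a finite cover with $b_2=b_1>0$ (Agol [A]; see [AFW] for the non-hyperbolic cases). So a closed $P$ has finite fundamental group and is spherical [P].

An open $P$ is aspherical, so an incompressible torus would give a cover homotopy equivalent to $T^2$. The assertion about surfaces follows from $H_2(P)=0$. $\square$

From now on $P$ is open. Let $\hat M$ be the cover of $M$ corresponding to $\pi_1(P^\circ)$, with the lifted metric. By van Kampen's theorem, $\hat M$ is the union of a copy of $P^\circ$ and simply connected manifolds $Y_a$, one attached along each boundary sphere.

**Lemma 5.2.** *For every compact $C\subset\hat M$, the inclusion $P^\circ\to P$ extends to a smooth embedding of a neighbourhood of $P^\circ\cup C$.*

*Proof.* Only finitely many $Y_a$ meet $C$. In each of them choose a connected domain $Y$ containing a neighbourhood of $\partial Y_a\cup(C\cap Y_a)$. The group $\pi_1(Y)$ dies in a larger domain $Y'\subset Y_a$. So $Y$ lifts to the universal cover of the double of $Y'$.

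By geometrization, that cover is a tree-like connected sum of copies of $S^3$ and $\mathbb R^3$. Its compact subsets therefore embed in $S^3$. Thus $Y$ embeds in a ball bounded by $\partial Y_a$, and we identify this ball with the cap. $\square$

**Proposition 5.3.** *Every compact subset of $P$ lies in a domain bounded by a sphere or a torus.*

*Proof.* It suffices to treat a connected domain $K\subset P$ whose boundary misses the caps.

*Step 1: constants.* Fix a closed ball $B\subset\operatorname{int}K^\circ$ and a connected domain $U\subset\hat M$ with $K^\circ\subset\operatorname{int}U$. Let $v_0$ be harmonic on $U\setminus B$, equal to $1$ on $\partial B$ and to $0$ on $\partial U$. Put
$$T_0=\sup_{K^\circ\setminus B}(-\log v_0),\qquad F_0=\int_{\partial B}|\nabla v_0|,\qquad C_0=\int_{\partial B}|H|\,|\nabla v_0| .$$
Choose $T$ with
$$4\pi(T-2T_0)>C_0+1. \tag{5.1}$$

*Step 2: coefficients.* Let $\rho:\hat M\to[0,\infty)$ be smooth and proper, with $|\nabla\rho|\le1$. Choose a cutoff $0\le\eta\le1$ that equals $1$ on $U$, is supported in some set $\{\rho<\ell\}$, and satisfies $|\nabla\eta|\le e^{-T}/F_0$.

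Choose a nonzero bump function $\psi\ge0$ supported in $(\ell,\ell+1)$, with $\psi(\rho)\le R/2$. The solution of $y'=\frac13y^2+\psi$, $y(0)=0$, blows up at a finite time $L$.

Use Lemma 5.2 to regard $\{\rho\le L\}$ as a subset of $P$, and extend its metric arbitrarily to $P$. Let $\Omega\subset P$ be a connected domain that contains this set in its interior and has no relatively compact complementary component. Choose $\Lambda>0$ with
$$\Lambda\ge\max_{\partial\Omega}|H|,\qquad\Lambda^2\ge\max_\Omega|R|.$$
Let $\theta$ be smooth, with $0\le\theta'\le1$, $\theta(s)=s$ for $s\le\Lambda$, and $\theta$ constant for $s\ge\sqrt2\Lambda$. Put $k=\theta(y(\rho))$ on $\{\rho<L\}$, and extend it to $\Omega$ by that constant.

Where $y(\rho)\le\sqrt2\Lambda$ we have $k^2\ge y^2/2$ and $|\nabla k|\le\frac13y^2+\frac12R$. Elsewhere $k$ is constant and at least $\Lambda$. Hence $k$ and $\eta$ have disjoint supports, and
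$$\tfrac12R+\tfrac23k^2-|\nabla k|\ge0\ \text{ on }\Omega,\qquad k\ge|H|\ \text{ on }\partial\Omega. \tag{5.2}$$

*Step 3: the equation.* We solve
$$\Delta u=\eta|\nabla u|^2-k|\nabla u|\ \text{ in }\Omega\setminus B,\qquad u|_{\partial B}=0,\qquad u|_{\partial\Omega}=T. \tag{5.3}$$
Multiply the right side by $s\in[0,1]$. Any solution satisfies a linear equation $\Delta u=\langle b,\nabla u\rangle$ with $b$ bounded. So the strong maximum principle and the Hopf lemma apply, and $0\le u\le T$.

The gradients of these solutions are bounded uniformly in $s$. Otherwise, rescale at a maximum point of $|\nabla u|$. The limit is a bounded nonconstant solution of $\Delta u=a|\nabla u|^2$, with $a$ constant, on $\mathbb R^3$ or on a half-space with constant boundary values. Then $e^{-au}$, or $u$ if $a=0$, is harmonic and contradicts Liouville's theorem.

The Leray–Schauder theorem now gives a solution $u\in C^{2,\alpha}$ of (5.3). Its Laplacian is Lipschitz, so $u\in W^{3,p}$ for all finite $p$. Hence almost every value is regular [DP]. The solution is smooth where $\phi=|\nabla u|$ is positive, which includes the boundary. Write $\Sigma_t=\{u=t\}$.

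The function $v=e^{-u}$ satisfies $\Delta v=v((1-\eta)\phi^2+k\phi)\ge0$. On $U\setminus B$ it is harmonic, so $v_0\le v\le1$ there. Thus $u\le T_0$ on $K^\circ\setminus B$, and $\phi\le|\nabla v_0|$ on $\partial B$. Integrating $\Delta v\ge0$ over $\{u\le t\}$ gives $\int_{\Sigma_t}\phi\le e^tF_0$. By the coarea formula,
$$\int|\nabla\eta|\,\phi^2\le1. \tag{5.4}$$

*Step 4: regular levels are connected.* Each component of a regular level $\Sigma_t$, $0<t<T$, bounds a domain in $P$. This domain lies in $\Omega$, by the choice of $\Omega$. It contains $B$, since otherwise $u$ would be constant on it. Two such domains would be nested, and $u$ would be constant between their boundaries.

So $\Sigma_t$ is connected and bounds a domain containing $B$. If $t>T_0$, this domain contains $K^\circ$. It then contains $K$, because $\Sigma_t$ cannot lie inside a cap.

*Step 5: the genus.* Where $\phi>0$, put $\nu=\nabla u/\phi$ and $f=\eta\phi-k$. Let $\mathrm{II}$, $H=\operatorname{div}\nu$ and $\kappa$ be the second fundamental form, mean curvature and Gauss curvature of the levels. Then
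$$\Delta u=f\phi,\qquad\partial_\nu\phi=\phi(f-H).$$
The Bochner formula and the Gauss equation give
$$\Delta\phi=\tfrac\phi2\big(R-2\kappa+|\mathrm{II}|^2+H^2\big)+\phi^{-1}|\nabla^{\Sigma_t}\phi|^2+\partial_\nu\Delta u .$$
Since $|\mathrm{II}|^2\ge H^2/2$,
$$\phi^{-1}\Delta\phi+\kappa\ge\tfrac12R+\tfrac34H^2-Hf+f^2+\partial_\nu f .$$

Off the support of $k$ we have $\partial_\nu f=\phi\,\partial_\nu\eta+f(f-H)$. There the right side equals
$$\tfrac12R+\tfrac14H^2+2\big(f-\tfrac12H\big)^2+\phi\,\partial_\nu\eta .$$
Off the support of $\eta$ it equals $\frac12R+\frac34H^2+Hk+k^2-\partial_\nu k$, which is at least $\frac12R+\frac23k^2-|\nabla k|$. By (5.2), in both regions
$$\Delta\phi+|\nabla\eta|\,\phi^2\ge-\kappa\,\phi. \tag{5.5}$$

To integrate across the critical set, put $\phi_\varepsilon=(\phi^2+\varepsilon)^{1/2}$. Almost everywhere,
$$\phi_\varepsilon\Delta\phi_\varepsilon\ge\operatorname{Ric}(\nabla u,\nabla u)+\langle\nabla u,\nabla\Delta u\rangle\ge-C\phi .$$
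So $\Delta\phi_\varepsilon\ge-C$, and $\Delta\phi_\varepsilon\ge0$ almost everywhere on $\{\phi=0\}$. Fatou's lemma and the divergence theorem give
$$\int_{\{\phi>0\}}\Delta\phi\le-\int_{\partial\Omega}\phi(k+H)+\int_{\partial B}\phi(H-\phi)\le C_0 .$$
With (5.4), (5.5), the coarea formula and Gauss–Bonnet, this yields
$$-2\pi\int_0^T\chi(\Sigma_t)\,dt\le C_0+1 .$$
Every regular level has $\chi\le2$. If all regular levels with $T_0<t<T$ had genus at least two, the left side would be at least $4\pi(T-2T_0)$. This contradicts (5.1). $\square$

## 6. Identifying the open pieces

**Lemma 6.1.** *For each compact $C\subset\hat M$ there is a domain $C'\supset C$ with the following property. If $\Sigma$ is a two-sided stable minimal surface without boundary, properly embedded in $\operatorname{int}C'$, then $\int_FR\le9\pi$ for every connected subsurface $F\subset\Sigma\cap C$.*

*Proof.* A complete connected two-sided stable minimal immersion satisfies $\int R\le8\pi$. In the compact case, test stability with a constant. In the noncompact case there is a positive Jacobi function $w$, and $w^2g_\Sigma$ is complete [FC]. Its curvature form is $(\kappa-\Delta\log w)\,dA\ge\frac12R\,dA$, so Cohn-Vossen's inequality applies.

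Suppose $F_i\subset\Sigma_i$ are counterexamples for an exhausting sequence of domains, and pick $x_i\in F_i$. By Schoen's curvature estimate [S], a subsequence of $(\Sigma_i,x_i)$ converges to a pointed immersion of the above kind. So for each $r$, the intrinsic balls satisfy $\limsup\int_{B_r(x_i)}R\le8\pi$.

The curvature estimate also gives $a>0$ such that $\int R\ge a$ on each intrinsic unit ball centred in $C$. If $F_i$ leaves $B_{2m}(x_i)$, then by connectedness $B_{2m+1}(x_i)$ contains $m$ disjoint such balls. Fix $m>9\pi/a$. For large $i$ we get $F_i\subset B_{2m}(x_i)$, and hence $\int_{F_i}R\le9\pi$, a contradiction. $\square$

**Theorem 6.2.** *An open irreducible piece $P$ is diffeomorphic to $\mathbb R^3$ or $S^1\times\mathbb R^2$.*

*Proof.* If every compact set lies in a ball, then $P\cong\mathbb R^3$. Assume that some compact set lies in no ball.

*Step 1: solid tori.* Let $V$ be a domain from Proposition 5.3 that contains this set. By irreducibility, $\partial V$ is not a sphere. So it is a torus, which is compressible by Lemma 5.1. It does not compress to the outside, since $V$ would then lie in a ball. Hence it compresses to the inside, and $V$ is a solid torus.

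Thus $P$ is exhausted by solid tori $V_1\subset V_2\subset\cdots$, none of which lies in a ball. Let $\gamma$ be a core of $V_1$. After an isotopy, $\gamma$ and all the $\partial V_j$ miss the caps.

For $i<j$, let $I(V_i,V_j)$ be the least number of intersection points of a core of $V_i$ with a meridian disc of $V_j$. It is positive, because $V_i$ lies in no ball. By Schubert's product formula [Sch],
$$I(V_1,V_j)=\prod_{i<j}I(V_i,V_{i+1}). \tag{6.1}$$

*Step 2: $I(V_1,V_j)$ is bounded.* Fix $j$. Apply Lemma 6.1 to a compact neighbourhood $C$ of $V_j^\circ$ in $\hat M$, and embed $C'$ in $P$ by Lemma 5.2. Choose $l>j$ with $C'\subset\operatorname{int}V_l$. Extend the metric of $C'$ to $V_l$ so that $\partial V_l$ is strictly convex. By Meeks and Yau [MY2], a meridian of $V_l$ bounds an embedded least-area disc $D$. After moving $\partial V_j^\circ$ slightly, we may assume it is transverse to $D$.

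Some curve of $D\cap\partial V_j$ is essential on $\partial V_j$. Otherwise surgery would give a meridian disc of $V_l$ missing $V_j$, and $V_j$ would lie in a ball. Among the essential curves choose one, $\mu$, that is innermost on $D$. Cut the subdisc bounded by $\mu$ along $\partial V_j^\circ$, and let $F$ be the part adjacent to $\mu$.

The surface $F$ is planar, and its boundary curves other than $\mu$ bound discs in $\partial V_j^\circ$. Since $\partial V_j$ does not compress to the outside, $F\subset V_j^\circ$. Fill those curves with disjoint discs in the caps and in an outer collar of $V_j$. This gives a meridian disc of a slight enlargement of $V_j$ that agrees with $F$ near $\gamma$.

Fix a tubular neighbourhood $\gamma\times D^2\subset\operatorname{int}V_1^\circ$, independent of $j$. On it $R$ has a positive lower bound. So Lemma 6.1 bounds the area of $F\cap(\gamma\times D^2)$ independently of $j$. By the area formula for the projection to $D^2$, some core $\gamma\times\{z\}$ meets $F$ transversally in a number of points bounded independently of $j$.

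By (6.1), after discarding finitely many $V_j$ and renaming, we have $I(V_j,V_{j+1})=1$ for all $j$. From now on $\gamma$ is a core of the new $V_1$, again missing the caps.

*Step 3: knots.* Cut $V_{j+1}$ along a meridian disc that meets the core of $V_j$ once. This shows that the core of $V_j$ is obtained from that of $V_{j+1}$ by tying a local knot $k_j$. If $k_j$ is trivial, then $V_{j+1}\setminus\operatorname{int}V_j\cong T^2\times[0,1]$. So if all but finitely many $k_j$ are trivial, then $P\cong S^1\times\mathbb R^2$.

Suppose infinitely many are nontrivial. In $V_{j+1}$, the curve $\gamma$ is a core with the local knots $k_1,\dots,k_j$ tied in it. So there are arbitrarily many disjoint balls in $P$, each meeting $\gamma$ in a knotted arc.

Since $P\simeq S^1$, we have $H^2(P;\mathbb Z/2)=0$. So there is a double cover $N\to P$ branched along $\gamma$. The double cover of $S^3$ branched along a nontrivial knot is not $S^3$ [Wa]. Hence $N$ has connected sum decompositions with arbitrarily many nontrivial summands.

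Let $W\subset N$ be the preimage of $P^\circ$, and let $K\subset W$ be the preimage of a tubular neighbourhood of $\gamma$. Attach two copies of each $Y_a$ to $W$. The result $X$ is a branched double cover of $\hat M$. Pull back the metric and smooth it inside $K$. Then $(X,K)$ is admissible.

The collapse map $X\to N$ is an isomorphism on $\pi_1$, so it lifts to all finite covers. We may choose it to send $X\setminus K$ into $N\setminus K$. The manifold $P\setminus\gamma$ is irreducible because $\gamma$ lies in no ball, so $\pi_2(N\setminus K)=0$. Thus $(*)$ holds, and Lemma 4.1 bounds the number of summands of $N$. This is a contradiction. $\square$

**Proof of necessity in Theorem A.** Theorem 4.3 gives a sphere system with irreducible pieces. By Lemma 5.1 and Theorem 6.2, each piece is spherical, $\mathbb R^3$ or $S^1\times\mathbb R^2$. Cut each $\mathbb R^3$ further along an exhausting sequence of spheres that miss the caps. The resulting pieces are copies of $S^3$. $\square$

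**Proof of the Corollary.** By Kazdan's theorem [K], $M$ has a complete metric with $R>0$. Part 1 follows from Theorem A and van Kampen's theorem. Part 2 is Theorem 6.2 for the empty sphere system. In part 3, (T2) excludes pieces $S^1\times\mathbb R^2$, and the construction of §2 gives $R\ge1$. $\square$

## 7. Boundary and non-orientable manifolds

We use Tucker's theorem [T]. Let $Q$ be a connected irreducible 3-manifold with no two-sided projective plane. Suppose that every component of the complement of every compact polyhedron in $Q$ has finitely generated fundamental group. Then $Q$ is obtained from a compact manifold by deleting a closed subset of its boundary.

### 7.1. Proof of Theorem B

The doubles of the three listed pieces with boundary are $S^3$ and, in two ways, $S^1\times\mathbb R^2$. In each case the doubling reflection is an isometry of the metric used in §2. The equivariant construction gives a reflection-invariant complete metric with $R>0$ on the double $DM$. Its restriction to $M$ has totally geodesic boundary. This proves sufficiency.

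Conversely, suppose $M$ has a complete metric with $R>0$ and $H\ge0$. Frerichs's deformation theorem [F], which allows noncompact boundary, gives a complete metric with $R>0$ on $DM$.

Run the proof of Theorem 4.3 on $DM$ with reflection-invariant domains $C_i$. Split each $U_k\cap M$ along finitely many spheres and discs with boundary in $\partial M$. Do this so that the pieces are irreducible and the remaining part of $\partial M$, together with the copies of the discs, is incompressible. The doubles of these pieces are irreducible. So the doubled spheres and discs generate $\langle U_k\rangle$.

Perform the surgeries in $M$, along innermost discs and outermost half-discs of the even surfaces. They double to surgeries of spheres. We obtain a locally finite family of spheres and discs in $M$ whose double is a sphere system with irreducible pieces.

Pieces of $M$ without boundary are handled as in Theorem A. Let $Q$ be a piece with boundary. Then $DQ$ is spherical, $\mathbb R^3$ or $S^1\times\mathbb R^2$. Since $Q$ is a retract of $DQ$, it is irreducible, $\pi_1(Q)$ injects into $\pi_1(DQ)$, and
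$$H_*(DQ;\mathbb Z)\cong H_*(Q;\mathbb Z)\oplus H_*(Q,\partial Q;\mathbb Z). \tag{7.1}$$
If $Q$ is compact, then $b_1(Q)=0$. So $\partial Q$ consists of spheres, and $Q$ is a ball.

If $Q$ is noncompact, Tucker's condition passes from $DQ$ to $Q$ by folding. So $Q$ is a ball or a solid torus with a closed subset of the boundary deleted. By (7.1), $\partial Q$ consists of one or two open discs in the first case, and is an open longitudinal annulus in the second. Hence $Q$ is a half-space, $\mathbb R^2\times[0,1]$ or $S^1\times\mathbb R\times[0,\infty)$. A half-space splits further into balls along a locally finite family of discs. $\square$

### 7.2. Proof of Theorem C

One direction is immediate. For the other, let $M$ be the orientation cover and $\tau$ its deck involution, and suppose $M$ has a complete metric with $R>0$.

Run the proof of Theorem 4.3 with $\tau$-invariant domains. By [MY1], $\pi_2$ of each component of $U_k/\tau$ is generated by finitely many disjoint embedded spheres and projective planes. Replace the one-sided planes by the boundaries of their tubular neighbourhoods. Intersection curves of two-sided spheres and projective planes are two-sided in both surfaces, so they bound discs in both. The surgeries can therefore be performed in $M/\tau$.

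We obtain a $\tau$-invariant sphere system whose pieces are spherical, $\mathbb R^3$ or $S^1\times\mathbb R^2$. Extend $\tau$ linearly over the caps. Its fixed points are then centres of caps. By §2, it suffices to find an invariant complete metric with $R>0$ on each piece $P$ preserved by $\tau$.

Smooth finite group actions on closed geometric 3-manifolds preserve a locally homogeneous metric, which can be taken round in the spherical case [DL]. Smooth finite group actions on $\mathbb R^3$ are conjugate to orthogonal actions [KS], and so preserve a paraboloid metric. This leaves $P=S^1\times\mathbb R^2$.

By Smith theory, $\tau$ has finitely many fixed points in $P$. Choose an invariant connected domain containing them and a core circle. Let $E$ be the closure of its unbounded complementary component. Then $\pi_2(E)=0$, and Tucker's theorem shows that the end of $E/\tau$ is a product. Hence $\tau$ extends to a compact solid torus with interior $P$.

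On the double $S^2\times S^1$, the involution $\tau$ and the doubling reflection preserve a metric modelled on $S^2\times\mathbb R$ [DL]. The boundary torus is totally geodesic in this metric. So the universal cover of $P$ is the product of an open hemisphere and $\mathbb R$, and the deck transformations and the lifts of $\tau$ lie in $O(2)\times\operatorname{Isom}(\mathbb R)$. Replacing the hemisphere $O(2)$-equivariantly by a paraboloid gives the required metric. $\square$
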